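# Adaptive data analysis is nearly free when the analyst has no private information

Claude

*Autonomous unpublished manuscript*

**Abstract.** Answering $k$ adaptive statistical queries about $d$-bit data requires about $\min(\sqrt k,\sqrt d)$ samples, but the attacks behind this bound give the analyst private knowledge of the population. Elder (2016) and Nissim, Stemmer and Tsfadia (2023) asked what happens when the analyst and the mechanism share the same prior. We prove that, for every prior, $d^{o(1)}(\log k/\alpha)^{2+o(1)}$ samples suffice for accuracy $\alpha$. In any polynomial dimension, $n$ samples therefore answer $\exp(n^{1/2-o(1)})$ adaptive queries to constant accuracy. The previous general guarantee was $\tilde O(n^2)$ queries. We also prove that some dependence on $d$ is necessary: in exponential dimension, every mechanism needs $\Omega(\sqrt k/\alpha)$ samples. The main tool is a new information inequality for exchangeable samples.

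## 1. Introduction

Cummings, Ligett, Nissim, Roth and Wu [CLN+16], following [DFH+15], asked how conclusions drawn from a sample can remain valid when the sample is reused adaptively. The basic quantitative form of this question is a game.

Let $\mathcal X$ be a finite set with $|\mathcal X|\le 2^d$. A *mechanism* receives $n$ independent samples from a distribution $P$ on $\mathcal X$. An *analyst* asks queries $q_1,\dots,q_k:\mathcal X\to[0,1]$, each chosen after seeing the previous answers. The mechanism must answer every query within $\alpha$ of $Pq_i=\mathbb E_{x\sim P}\,q_i(x)$, except with probability $\beta$. For nonadaptive queries, $O(\log(k/\beta)/\alpha^2)$ samples suffice.

### Previous results

**Analysts who know $P$.** Differential privacy gives $n=\tilde O(\sqrt k/\alpha^2)$ [DFH+15, BNS+16]. This is optimal among mechanisms with the robust generalization guarantee of [CLN+16], as shown in [NSS+18]. For general mechanisms, Gribelyuk et al. [GLL+26] recently proved

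$$n=\tilde O\Big(\frac1{\alpha^2}+\min\Big\{\frac{\sqrt k}{\alpha},\frac{\sqrt d}{\alpha^2}\Big\}\Big).\tag{1}$$

The dependence on $\sqrt k$ and $\sqrt d$ is necessary [HU14, SU15, LT25]. However, these lower bounds use an analyst who already knows the population she is studying.

**Analysts with no private information.** Elder [Eld16a] removed this asymmetry. In his *Bayesian model*, $P$ is drawn from an arbitrary prior $\pi$ known to both players, and the analyst's coins are independent of $P$, the sample and the mechanism's coins. A mechanism is *$(\alpha,\beta)$-accurate for $\pi$* if, against every such analyst, all its answers are within $\alpha$ with probability at least $1-\beta$. The probability includes the draw of $P$. Both players are computationally unbounded.

Elder asked whether the nonadaptive sample complexity can be achieved in this model. He showed that it can for Dirichlet priors [Eld16b]. He also showed that, for some priors, mechanisms answering with a function of the posterior mean fail after $\tilde O(n^4)$ queries [Eld16a].

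Nissim, Stemmer and Tsfadia [NST23] studied the same model under the name *balanced adversaries*. Assuming public-key cryptography, they showed that efficient mechanisms fail after $\tilde O(n^2)$ queries. They also showed that attacks of the known form cannot defeat unbounded mechanisms, and left open whether such mechanisms can answer many more queries.

To our knowledge, (1) remained the best upper bound for general priors, and the nonadaptive bound remained the best lower bound against all mechanisms.

### New results

Throughout, $d,k\ge1$ and $\alpha,\beta\in(0,1/2]$, and $\log$ has base 2. For $x\ge16$, put

$$\Psi(x)=\exp\big(\sqrt{\ln x}\,\ln\ln x\big)=x^{o(1)}.$$

**Theorem 1.** There is an absolute constant $C$ such that every prior on distributions over $\mathcal X$ has an $(\alpha,\beta)$-accurate mechanism for $k$ adaptive queries with

$$n\le\frac{\log^2(k/\beta)\,\log(1/\beta)}{\alpha^2}\cdot\Psi\Big(\frac{16\,d\log(k/\beta)}{\alpha}\Big)^{C}.\tag{2}$$

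The theorem tolerates some private information. If the analyst receives $s$ arbitrary bits about $P$, replace $\beta$ by $2^{-s}\beta$ and take a union bound over those bits.

The same bound holds without a prior when the analyst's code is known.

**Theorem 2.** Let $A$ be any algorithm making at most $k$ adaptive statistical queries on $\mathcal X$. There is a simulator, using the number of samples in (2), with the following property. For *every* distribution $P$, with probability at least $1-\beta$, it produces an execution of $A$ in which every answer is within $\alpha$ of the truth.

Thus any statistical problem solvable with $k$ queries of tolerance $\alpha$ has sample complexity $d^{o(1)}(\log k/\alpha)^{2+o(1)}$. Neither theorem can be made independent of $d$.

**Theorem 3.** There are constants $c,k_0>0$ such that, for all $k\ge k_0$ and $\alpha\le1/200$, there are a domain with $d\le2^k$, a prior, and a deterministic analyst asking at most $k$ queries, with the following property. Every mechanism that answers this analyst within $\alpha$ with probability at least $2/3$ needs $n\ge c\sqrt k/\alpha$.

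A single query needs $\Omega(1/\alpha^2)$ samples. So Theorem 3 and (1) determine the sample complexity of the Bayesian model in unrestricted dimension: it is $\tilde\Theta(\sqrt k/\alpha+1/\alpha^2)$.

For constant $\alpha$ and $\beta$, the sample complexities compare as follows.

| | $k\le d\le\mathrm{poly}(k)$ | unrestricted $d$ |
|---|---|---|
| Analyst knows $P$ | $\tilde\Theta(\sqrt k)$ | $\tilde\Theta(\sqrt k)$ |
| Shared prior, previously | between $\log k$ and $\tilde O(\sqrt k)$ | between $\log k$ and $\tilde O(\sqrt k)$ |
| Shared prior, this paper | $k^{o(1)}$ | $\tilde\Theta(\sqrt k)$ |

Our mechanisms are not computationally efficient. Under the assumptions of [NST23], this is unavoidable.

### The idea

To defeat a Bayesian mechanism, the analyst must find queries that a fresh sample can answer but the mechanism's own samples cannot. Suppose a short transcript could produce many such queries. By exchangeability, a similar transcript would exist for every choice of which samples are used and which are fresh. The samples would then hold more independent secrets than fit in $d$ bits each. Section 2 makes this precise.

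Section 3 applies the resulting inequality to a hierarchy of posterior estimates, each checked against the next. Hierarchies in which corrections become geometrically rarer also appear in [GLL+26], where they are controlled through differential privacy. Section 4 obtains the stated dependence on $k$, $\alpha$ and $\beta$. Section 5 proves Theorem 3.

## 2. An information inequality for exchangeable samples

Entropy and mutual information are measured in nats. Let $\mathcal Y$ be a finite set with $\ln|\mathcal Y|\le\Delta$, where $\Delta\ge1$. Let $P$ be a random distribution on $\mathcal Y$. Given $P$, let $Y_1,Y_2,\dots$ and $Y'_1,Y'_2,\dots$ be independent samples from $P$.

Let $U$ be any function of finitely many of the $Y_i$. We think of $U$ as a transcript and of the $Y'_i$ as fresh samples. Define

$$G(t,s)=I(U;\,Y_{\le t},Y'_{\le s}).$$

**Lemma 4.** For integers $j,L\ge2$, $s\ge1$, $t\ge0$ and $t'\ge t+jLs$,

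$$G(t',js)-G(t',0)\le j\,\big[G(t',js)-G(t,s)\big]+\frac{js\Delta}{L^{j-1}}.$$

The proof uses conditionally independent copies, a technique of Zhang and Yeung [ZY98]. The counting is in the spirit of lower bounds for conference keys [BDH+92].

*Proof.* Write $b=G(t',js)-G(t',0)$ and $a=G(t',js)-G(t,s)$.

Let $\Omega$ be a sequence distributed as $Y_{\le t'+js}$. Split it into $jL$ groups $X_{r,i}$ of $s$ samples each, where $r\in[j]$ and $i\in[L]$, and a base $C$ of $t'-j(L-1)s\ge t$ samples.

A vector $z\in[L]^j$ *selects* the groups $X_{1,z_1},\dots,X_{j,z_j}$. Reorder $\Omega$ to list $C$ first, then the unselected groups, then the selected groups. Call the result $\Omega^z$. By exchangeability, $\Omega^z$ is distributed as $(Y_{\le t'},Y'_{\le js})$.

Draw $V_z$ from the conditional law of $U$ given $(Y_{\le t'},Y'_{\le js})=\Omega^z$. Make these draws independent for different $z$, given $\Omega$. Permuting the $Y'_i$ preserves their joint law with $U$ and the $Y_i$. Hence, for every $z$ and $r$,

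$$I(V_z;\Omega\mid C,\text{ groups not selected by }z)=b,\qquad I(V_z;\Omega\mid C,X_{r,z_r})\le a.\tag{3}$$

For any subcollection $\Omega_0$ of the samples in $\Omega$, we have $I(W;\Omega\mid\Omega_0)=H(W\mid\Omega_0)-H(W\mid\Omega)$. This gives two facts.

- **(i)** Enlarging $\Omega_0$ cannot increase $I(W;\Omega\mid\Omega_0)$.
- **(ii)** If $W$ is a tuple of the $V_z$, then $I(W;\Omega\mid\Omega_0)$ is at most the sum of the corresponding $I(V_z;\Omega\mid\Omega_0)$. This uses their independence given $\Omega$.

For a prefix $u\in[L]^r$, where $0\le r\le j$, let $W_u$ be the tuple of all $V_z$ with $z$ extending $u$. Let $C_u$ consist of $C$ and the groups $X_{r',i}$ with $r'\le r$ and $i<u_{r'}$. Put

$$\Phi(u)=I(W_u;\Omega\mid C_u).$$

For a full vector $z$, the collection $C_z$ contains no selected group. So $\Phi(z)\ge b$ by (3) and (i).

For $r<j$ we have $C_{ui}=(C_u,X_{r+1,1},\dots,X_{r+1,i-1})$. The chain rule gives

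$$\begin{aligned}
\Phi(u)&\ge\sum_{i=1}^L I(W_u;X_{r+1,i}\mid C_{ui})
\ \ge\ \sum_{i=1}^L I(W_{ui};X_{r+1,i}\mid C_{ui})\\
&=\sum_{i=1}^L\Big[\Phi(ui)-I(W_{ui};\Omega\mid C_{ui},X_{r+1,i})\Big].
\end{aligned}$$

Each of the $L^{j-r-1}$ vectors extending $ui$ selects $X_{r+1,i}$. By (3), (i) and (ii), each subtracted term is at most $L^{j-r-1}a$. Therefore

$$\Phi(u)\ge\sum_i\Phi(ui)-L^{j-r}a.$$

Summing over the prefixes of each length yields $\Phi(\emptyset)\ge L^j(b-ja)$. On the other hand, $\Phi(\emptyset)\le H(\Omega\mid C)\le jLs\Delta$. ∎

The next lemma says that, given a typical prefix of the sample, a fresh point reveals only a small fraction of the entropy of $U$. This holds however $U$ depends on that prefix.

**Lemma 5.** Let $\lambda\in(0,1/2]$ and let $j\ge2$ be an integer. There are positive integers $K,w$, depending only on $\Delta,\lambda,j$, with

$$Kw\le\Delta^{1/(j-1)}\lambda^{-O(j\log j)},$$

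such that for every $t\ge0$,

$$\frac1K\sum_{\kappa=1}^K I(U;Y'_1\mid Y_{\le t+\kappa w})\le\lambda\,\big(H(U\mid Y_{\le t})+1\big).$$

*Proof.* Take

$$h=\lceil j\ln(2/\lambda)\rceil,\quad K=\lceil2j/\lambda\rceil,\quad L=\big\lceil(j^h\Delta/\lambda)^{1/(j-1)}\big\rceil,\quad w=Lj^h.$$

Since $j^h\le j(2/\lambda)^{j\ln j}$, the bound on $Kw$ holds. Put $t_\kappa=t+\kappa w$, $B=H(U\mid Y_{\le t})$, and

$$g(s)=\frac1K\sum_{\kappa=1}^K\big[G(t_\kappa,s)-G(t_\kappa,0)\big].$$

Then $g(s)\le B$ for all $s$, and our goal is to bound $g(1)$.

For $s\le j^{h-1}$, apply Lemma 4 to each pair $(t_{\kappa-1},t_\kappa)$ and average over $\kappa$. The differences $G(t_\kappa,s)-G(t_{\kappa-1},s)$ telescope, giving

$$g(js)\le j\big[g(js)-g(s)\big]+\frac jK\big[G(t_K,s)-G(t_0,s)\big]+\frac{js\Delta}{L^{j-1}}.$$

The second bracket is at most $B$. Rearranging,

$$g(s)\le\Big(1-\frac1j\Big)g(js)+\frac BK+\frac{s\Delta}{L^{j-1}}.$$

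Iterate this over $s=1,j,\dots,j^{h-1}$ to obtain

$$g(1)\le e^{-h/j}B+\frac{jB}K+\frac{j^h\Delta}{L^{j-1}}\le\lambda B+\lambda.\qquad∎$$

## 3. A mechanism for constant accuracy

**Proposition 6.** Let $\Delta\ge16$, $\ln|\mathcal Y|\le\Delta$ and $k\le\Delta$. Every prior on distributions over $\mathcal Y$ has a deterministic $(1/5,1/4)$-accurate mechanism for $k$ queries. It uses $n\le\Psi(\Delta)^{O(1)}$ samples, where $n$ does not depend on the prior. Its answers lie in $\{0,0.1,\dots,1\}$.

### Parameters

Set

$$\delta=\frac1{500},\quad\Lambda=\lceil\log(k/\delta)\rceil,\quad\gamma=\frac1{40\Lambda},\quad\lambda=\frac{\gamma^2\delta}{\Lambda^2},\quad j=1+\Big\lceil\frac{\sqrt{\ln\Delta}}{\ln\ln\Delta}\Big\rceil.$$

Take $K,w$ from Lemma 5. Both $\log j$ and $\log(1/\lambda)$ are $O(\ln\ln\Delta)$, so $Kw\le\Psi(\Delta)^{O(1)}$. Define

$$T_\ell=\ell Kw\quad(0\le\ell\le\Lambda),\qquad n=T_{\Lambda+1}=T_\Lambda+\lceil450\ln(2k/\delta)\rceil.$$

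Then $n\le\Psi(\Delta)^{O(1)}$. The sample is $S=(Y_1,\dots,Y_n)$. Write $\langle x\rangle$ for $x$ rounded to the nearest multiple of $0.1$.

### The mechanism

The mechanism writes one record in each round. It maintains the set $\mathcal S\subseteq\mathcal Y^n$ of samples consistent with the records so far. Initially, $\mathcal S$ contains all samples of positive probability under the prior. On receiving a query $q$, it does the following.

1. For each $t\le n$, compute the posterior mean
$$p_t=\mathbb E[Pq\mid Y_{\le t},\ S\in\mathcal S],$$
treating $q$ and $\mathcal S$ as fixed.

2. Define *references* $r_\ell$ and *forecasts* $f_\ell$ by
$$r_\ell=p_{T_\ell}\quad(1\le\ell\le\Lambda+1),\qquad f_\ell=\frac1K\sum_{\kappa=1}^Kp_{T_{\ell-1}+\kappa w}\quad(1\le\ell\le\Lambda).$$

3. Set $\sigma_0=1$. For $1\le\ell\le\Lambda$, set
$$\sigma_\ell=\begin{cases}\operatorname{sign}(r_\ell-f_\ell)&\text{if }|r_\ell-f_\ell|>\gamma,\\ \operatorname{sign}(r_{\ell+1}-f_\ell)&\text{if }|r_\ell-f_\ell|\le\gamma<|r_{\ell+1}-f_\ell|,\\ 0&\text{otherwise.}\end{cases}$$
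Level $\ell$ is *flagged* if $\sigma_\ell\ne0$. Let $Z_\ell=(\sigma_\ell,\langle r_{\ell+1}\rangle)$ if it is flagged, and $Z_\ell=\bot$ otherwise.

4. Answer $\langle r_{\ell^*+1}\rangle$, where $\ell^*$ is the highest flagged level.

5. Record $(Z_0,\dots,Z_\Lambda)$. Remove from $\mathcal S$ every sample that would have produced a different record in this round.

### Analysis

It suffices to consider a deterministic analyst. Let $U_i$ be the record of round $i$, and let $U=(U_1,\dots,U_k)$. This is a function of $S$.

The records $U_{<i}$ determine the earlier answers, and hence $q_i$ and the current set $\mathcal S$. By induction, $\mathcal S$ is exactly the set of samples that produce those records. Write $\mu_i=Pq_i$ and $v_i=q_i(Y'_1)$, where $Y'_1$ is a fresh sample. In round $i$ we then have

$$p_t(i)=\mathbb E[\mu_i\mid Y_{\le t},U_{<i}]=\mathbb E[v_i\mid Y_{\le t},U_{<i}].\tag{4}$$

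Let $N_\ell$ be the expected number of rounds in which level $\ell$ is flagged. Let $M_\ell=\max_{\ell'\ge\ell}N_{\ell'}$, so that $M_0=k$.

**Step 1: flags carry information about a fresh sample.** For $1\le\ell\le\Lambda$, put

$$I_\ell=\frac1K\sum_{\kappa=1}^KI(U;Y'_1\mid Y_{\le T_{\ell-1}+\kappa w}).$$

We claim that

$$N_\ell\le\frac{I_\ell}{2\gamma^2}.\tag{5}$$

Fix a round $i$. Let $E_1$ and $E_2$ be the events that the first and second cases in the definition of $\sigma_\ell$ occur. Both $f_\ell$ and $\sigma_\ell\mathbf1_{E_1}$ are functions of $(Y_{\le T_\ell},U_{<i})$. The variable $\sigma_\ell\mathbf1_{E_2}$ is a function of $(Y_{\le T_{\ell+1}},U_{<i})$. By (4),

$$\mathbb E[\sigma_\ell(v_i-f_\ell)]=\mathbb E\big[\mathbf1_{E_1}|r_\ell-f_\ell|\big]+\mathbb E\big[\mathbf1_{E_2}|r_{\ell+1}-f_\ell|\big]\ge\gamma\Pr[\sigma_\ell\ne0].\tag{6}$$

For any $t$, let $p_t^+(i)=\mathbb E[v_i\mid Y_{\le t},U_{\le i}]$. Since $\sigma_\ell(i)$ is determined by $U_i$,

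$$\mathbb E\big[\sigma_\ell(i)(v_i-p_t(i))\big]=\mathbb E\big[\sigma_\ell(i)(p_t^+(i)-p_t(i))\big].$$

Pinsker's inequality and the chain rule give

$$\sum_i\mathbb E\big(p^+_t(i)-p_t(i)\big)^2\le\frac12\sum_iI(U_i;Y'_1\mid Y_{\le t},U_{<i})=\frac12I(U;Y'_1\mid Y_{\le t}).$$

Now sum (6) over $i$, expand $f_\ell$ as an average over $\kappa$, and apply Cauchy–Schwarz. Since $\sum_i\mathbb E\,\sigma_\ell(i)^2=N_\ell$, we get $\gamma N_\ell\le\sqrt{N_\ell I_\ell/2}$. This proves (5).

**Step 2: rare flags have little entropy.** Each $Z_\ell(i)$ takes at most 22 values other than $\bot$. Compare its law with the distribution that gives $\bot$ weight 1 and each other value weight $1/(22k)$, after normalization. Entropy is at most cross-entropy, so

$$H(Z_\ell(i))\le\Pr[Z_\ell(i)\ne\bot]\,\ln(22k)+1/k.$$

As $\ln(22k)\le\Lambda$, it follows that $\sum_iH(Z_\ell(i))\le\Lambda N_\ell+1$.

For $\ell'\le\ell-2$, the variable $Z_{\ell'}(i)$ is a function of $(Y_{\le T_{\ell-1}},U_{<i})$. The chain rule therefore gives, for $1\le\ell\le\Lambda$,

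$$H(U\mid Y_{\le T_{\ell-1}})+1\le1+\sum_{\ell'=\ell-1}^{\Lambda}(\Lambda N_{\ell'}+1)\le2\Lambda^2(M_{\ell-1}+1).\tag{7}$$

**Step 3: flags decay geometrically.** Combining (5), Lemma 5 and (7),

$$N_\ell\le\frac\lambda{2\gamma^2}\cdot2\Lambda^2(M_{\ell-1}+1)=\delta(M_{\ell-1}+1)\le\frac{M_{\ell-1}}2+\delta.$$

This holds for every $1\le\ell\le\Lambda$, and $M_\ell$ is nonincreasing. Hence $M_\ell\le M_{\ell-1}/2+\delta$, and

$$N_\Lambda\le k2^{-\Lambda}+2\delta\le3\delta.$$

So, with probability at least $1-3\delta$, level $\Lambda$ is never flagged.

**Step 4: accuracy.** Define a shadow interaction using only $Y_{\le T_\Lambda}$. In each round, compute $Z_0,\dots,Z_{\Lambda-1}$ as the mechanism does, and set $Z_\Lambda=\bot$. If the resulting records ever have probability zero given $Y_{\le T_\Lambda}$, let all remaining shadow queries be zero. Whenever level $\Lambda$ is never flagged, the real and shadow queries coincide.

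Given $P$, the last $n-T_\Lambda$ samples are independent of the shadow queries. Let $\hat\mu_i$ be the empirical mean of the real query $q_i$ on these samples. Let $E$ be the event that $|\hat\mu_i-\mu_i|\le1/30$ for all $i$. Hoeffding's inequality for the shadow queries, together with Step 3, gives $\Pr[E^c]\le4\delta$.

Because $U$ is a function of $S$, we have $r_{\Lambda+1}(i)=\mathbb E[\mu_i\mid S]$. Since $\hat\mu_i$ is also a function of $S$,

$$|r_{\Lambda+1}(i)-\hat\mu_i|\le\frac1{30}+\Pr[E^c\mid S]\qquad\text{for all }i.$$

By Markov's inequality, $\Pr[E^c\mid S]\le1/30$ except with probability $120\delta$. So, except with probability $124\delta<1/4$, we have $|r_{\Lambda+1}(i)-\mu_i|\le1/10$ in every round.

Finally, each level $\ell>\ell^*$ is unflagged and so satisfies $|r_\ell-r_{\ell+1}|\le2\gamma$. Hence $|r_{\ell^*+1}-r_{\Lambda+1}|\le2\gamma\Lambda=1/20$. Rounding adds at most $1/20$, so the total error is at most $1/5$. This proves Proposition 6. ∎

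## 4. Proofs of Theorems 1 and 2

### Removing the prior

**Lemma 7.** Let $\Delta\ge16$ and $\ln|\mathcal Y|\le\Delta$. Let $A$ be a deterministic algorithm making at most $\Delta$ queries on $\mathcal Y$. There is a randomized simulator using $\Psi(\Delta)^{O(1)}$ samples that, for every $P$, produces with probability at least $3/4$ an execution of $A$ whose answers are all within $1/5$.

*Proof.* Take $n$ from Proposition 6. A pure strategy for the simulator maps each sample in $\mathcal Y^n$ to a sequence of answers in $\{0,0.1,\dots,1\}$. There are finitely many such strategies. The loss of a strategy at $P$ is the probability that some answer is inaccurate.

By Proposition 6, every prior admits a pure strategy with average loss at most $1/4$. By the minimax theorem, every finite set of distributions therefore admits a mixed strategy with loss at most $1/4$ at each of them.

For each $P$, the mixed strategies with loss at most $1/4$ form a closed subset of a compact simplex. These subsets have the finite intersection property, so they have a common point. ∎

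### Fitting a distribution to given analysts

Say that a distribution $\hat P$ *serves* a deterministic analyst within $\alpha$ if, when each of her queries $q$ is answered by $\hat Pq$, every answer is within $\alpha$ of $Pq$.

Fix deterministic analysts $A_1,\dots,A_N$, each asking $k$ queries. Let $\mathcal L(\hat P)$ be the list of the $2kN$ functions $q$ and $1-q$, where $q$ ranges over the queries they ask when answered by $\hat P$. An *update* chooses some $q\in\mathcal L(\hat P)$ and replaces $\hat P$ by the distribution proportional to $\hat P(x)e^{\alpha q(x)}$. Put

$$D=\lceil\log(2kN)\rceil,\qquad T=\lfloor8d/\alpha^2\rfloor.$$

**Proposition 8.** There is a procedure using

$$\alpha^{-2}D^2\log(1/\beta)\cdot\Psi(16dD/\alpha)^{O(1)}$$

samples whose output $\hat P$ is always obtained from the uniform distribution by at most $T$ updates. For every $P$, with probability at least $1-\beta/4$, the output serves all of $A_1,\dots,A_N$ within $\alpha$.

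The proof combines multiplicative weights, as in [HR10], with threshold queries on blocks of samples, as in [FS17].

*Proof.* Let $\rho=\lceil(56D/\alpha)^2\rceil$ and $\eta=\rho^{-1/2}$, so that $7\eta D\le\alpha/8$. We first describe a deterministic algorithm that asks queries about the block distribution $P^\rho$ on $\mathcal X^\rho$. Assume for now that these queries are answered within $1/5$.

*Estimating a block statistic.* Suppose $F:\mathcal X^\rho\to[-1,1]$ changes by at most $1/\rho$ when one coordinate changes. By the Efron–Stein inequality, $\operatorname{Var}F\le\eta^2/4$. Hence $\Pr[|F-\mathbb EF|\ge\eta]\le1/4$.

Ask the query $\mathbf1[F\ge c]$. An answer of at least $1/2$ implies $\Pr[F\ge c]\ge3/10$, and so $\mathbb EF>c-\eta$. A smaller answer similarly implies $\mathbb EF<c+\eta$. Binary search thus estimates $\mathbb EF$ within $2\eta$ using $O(\log\rho)$ queries.

*Finding a violated query.* For a nonempty sublist $\mathcal I$ of $\mathcal L(\hat P)$, define

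$$F_{\mathcal I}(x_1,\dots,x_\rho)=\max_{q\in\mathcal I}\Big(\frac1\rho\sum_{i=1}^\rho q(x_i)-\hat Pq\Big),\qquad\varphi(\mathcal I)=\mathbb EF_{\mathcal I}.$$

Each $\varphi(\mathcal I)$ can be estimated within $2\eta$ as above. Let $V=\max_{q\in\mathcal L(\hat P)}(Pq-\hat Pq)$. Then $\varphi(\mathcal L(\hat P))\ge V$, and $\varphi(\{q\})=Pq-\hat Pq$.

If $\mathcal I$ is split into halves $\mathcal I_1$ and $\mathcal I_2$, then

$$\varphi(\mathcal I)\le\max_b\varphi(\mathcal I_b)+\sum_{b=1}^2\mathbb E\big|F_{\mathcal I_b}-\varphi(\mathcal I_b)\big|\le\max_b\varphi(\mathcal I_b)+\eta.$$

Keeping the half with the larger estimate therefore decreases $\varphi$ by at most $5\eta$. After at most $D$ halvings, we reach a single query $q^*$ with $Pq^*-\hat Pq^*\ge V-5\eta D$.

*The main loop.* Start with $\hat P$ uniform. Find $q^*$ and estimate $Pq^*-\hat Pq^*$ within $2\eta$.

If the estimate is at most $3\alpha/8$, stop. In this case $V\le3\alpha/8+7\eta D\le\alpha/2$, so $\hat P$ serves all the analysts within $\alpha/2$.

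Otherwise $Pq^*-\hat Pq^*\ge\alpha/4$. Update with $q^*$ and repeat. By Hoeffding's lemma, the update changes $\mathrm{KL}(P\|\hat P)$ by

$$-\alpha Pq^*+\ln\hat Pe^{\alpha q^*}\le-\alpha(Pq^*-\hat Pq^*)+\alpha^2/8\le-\alpha^2/8.$$

The divergence starts at most $d$, so there are at most $T$ updates. We impose this limit even if the answers are inaccurate.

*Running the algorithm on samples.* Both the number of queries and $\ln|\mathcal X^\rho|$ are polynomial in $dD/\alpha$. By Lemma 7, the algorithm can be simulated with success probability at least $3/4$ using $\rho\,\Psi(16dD/\alpha)^{O(1)}$ samples from $P$.

Run $J=\lceil\log(8/\beta)\rceil$ independent simulations. Except with probability $\beta/8$, some candidate serves all the analysts within $\alpha/2$.

Then use $O(\alpha^{-2}\log(JkN/\beta))$ fresh samples to estimate $Pq$ for every $q$ in every candidate's list. Except with probability $\beta/8$, all these estimates are within $\alpha/4$. Output a candidate whose answers are all within $3\alpha/4$ of the estimates, or the uniform distribution if there is none. Outside the two failure events, such a candidate exists and serves all the analysts within $\alpha$. ∎

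**Proof of Theorem 2.** Draw the coins of $A$, apply Proposition 8 with $N=1$, and answer each query $q$ by $\hat Pq$. ∎

### Unknown analysts

**Proof of Theorem 1.** Fix a finite grid in $[0,1]$ that comes within $\alpha/4$ of every point. Our mechanism computes one distribution $\hat P$ from its sample. Given a query, it rounds the query pointwise to the grid, evaluates the result under $\hat P$, and rounds that value to the grid.

Against such a mechanism, an analyst with fixed coins acts as a *grid analyst*: a deterministic analyst who asks grid-valued queries and sees only rounded answers. There are finitely many grid analysts. It suffices that $\hat P$ serve the grid analyst within $\alpha/2$. We use Proposition 8, and the definitions of updates and of $T$, with $\alpha/2$ in place of $\alpha$.

Only finitely many distributions are reachable by at most $T$ updates using grid analysts. Let the mechanism's pure strategies be the maps from samples to these distributions. For the fixed prior, this defines a finite zero-sum game. By the minimax theorem, it suffices to achieve failure probability at most $\beta$ against each *known* distribution $\mathcal A$ over grid analysts.

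Draw $A_1,\dots,A_N$ independently from $\mathcal A$, where $N=\lceil(C_0Tk/\beta)^2\rceil$ for a large constant $C_0$. Apply Proposition 8 to them. We show that the output also serves a new analyst, by a sample compression argument [LW86, CLN+16].

Fix $P$. Call a distribution *bad* if it fails to serve $A\sim\mathcal A$ within $\alpha/2$ with probability greater than $\beta/2$.

A sequence of updates is described by a word of length at most $T$. Each letter specifies an analyst's index, a round, and a choice between $q$ and $1-q$. There are at most $(2kN+1)^T$ words. The distribution described by a fixed word depends only on the at most $T$ analysts it names, and is independent of the others. Hence the probability that some word describes a bad distribution serving all $N$ analysts is at most

$$(2kN+1)^T(1-\beta/2)^{N-T}\le\beta/4.$$

The total failure probability against $A\sim\mathcal A$ is therefore at most $\beta/4+\beta/4+\beta/2=\beta$.

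Finally, $D=O(\log(k/\beta)+\log(d/\alpha))$. Since $\ln x\le\Psi(x)$ and $\Psi(x^{O(1)})\le\Psi(x)^{O(1)}$, the sample size in Proposition 8 satisfies (2). ∎

## 5. Proof of Theorem 3

Fingerprinting attacks [Tar03, HU14, SU15] give each point a score measuring its correlation with the answers, and stop giving information to points with large scores. An analyst with no private information cannot compute these scores. We instead build the rule into the population: each point erases its own later coordinates when its score becomes large.

Our analyst never knows a true answer in advance, so the impossibility result of [NST23] does not apply to her.

### The construction

Let $\tau=\lfloor k/2\rfloor$, $R=2\sqrt\tau$ and $\varepsilon=200\alpha$. Consider the complete 4-ary tree of depth $\tau$, with the edges out of each internal node labelled by $(b,e)\in\{-1,1\}^2$.

A point $x\in\mathcal X$ has one coordinate $x_v\in\{-1,0,1\}$ for each internal node $v$. Thus $\log|\mathcal X|\le4^\tau\le2^k$. Define its scores by

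$$s_{\rm root}(x)=0,\qquad s_{v,(b,e)}(x)=s_v(x)+bx_v-e|x_v|.$$

**The prior.** Draw each $\theta_v$ independently and uniformly from $[-1,1]$. Define a distribution $Q_\theta$ by generating coordinates from the root downward.

- If $|s_v(x)|\le3R$, the point is *alive* at $v$. Then $x_v$ is a fresh $\pm1$ variable with mean $\theta_v$.
- Otherwise $x_v=0$. The score is then frozen, so all coordinates below $v$ are also zero.

The population is $P=\varepsilon Q_\theta+(1-\varepsilon)\delta_{\mathbf0}$, where $\delta_{\mathbf 0}$ is the point mass at the all-zero vector.

**The analyst.** She starts at the root. At node $v$, she asks for the means of $x_v$ and $\operatorname{sign}s_v(x)$, where $\operatorname{sign}0=0$. These queries are rescaled to $[0,1]$, so accurate answers have error at most $2\alpha=\varepsilon/100$ on the original scale. She lets $b$ and $e$ be the signs of the two answers, taking $+1$ for a zero answer, and follows the edge $(b,e)$.

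Call a root-to-leaf path $v_0,\dots,v_\tau$, with labels $(b_t,e_t)$, *valid* if for every $t<\tau$,

$$b_t\,\mathbb E_{Q_\theta}[x_{v_t}]\ge-\frac1{100}\qquad\text{and}\qquad e_t\,\mathbb E_{Q_\theta}[\operatorname{sign}s_{v_t}]\ge-\frac1{100}.$$

Both queries vanish at $\mathbf0$, so accurate answers produce a valid path. Along a path, write $\theta_t=\theta_{v_t}$ and

$$c_t=\sum_{u<t}(b_u\theta_u-e_u).$$

### Two properties of valid paths

**Claim 9.** On a valid path, $|c_t|\le2R$ for all $t\le\tau$, and $b_t\theta_t\ge-1/50$ for all $t<\tau$.

*Proof.* Fix $\theta$ and the path. Generate the path coordinates of $x\sim Q_\theta$ from independent signs $\xi_t$ with means $\theta_t$, setting $x_{v_t}=\xi_t$ while $x$ is alive. Let $m_t=\sum_{u<t}b_u(\xi_u-\theta_u)$. If $x$ is alive at all nodes before $v_t$, then $s_{v_t}=c_t+m_t$.

By Kolmogorov's maximal inequality, $\max_t|m_t|<R$ with probability at least $1-\tau/R^2=3/4$.

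Suppose inductively that $|c_u|\le2R$ for all $u\le t$, where $t<\tau$. Then, with probability at least $3/4$, the point is alive at $v_t$ and $|s_{v_t}-c_t|<R$. Since $\mathbb E[x_{v_t}]=\theta_t\Pr[\text{alive at }v_t]$, validity gives $b_t\theta_t\ge-1/50$.

If $c_t\ge R$, then $\mathbb E[\operatorname{sign}s_{v_t}]\ge1/2$. Validity forces $e_t=1$, so $c_{t+1}\in[c_t-2,c_t]$. The case $c_t\le-R$ is symmetric. If $|c_t|<R$, then $|c_{t+1}|\le R+2$. As $R\ge2$, every case gives $|c_{t+1}|\le2R$. ∎

**Claim 10.** With probability at least $5/6$ over $\theta$, every valid path satisfies $\sum_tb_t\theta_t>\tau/100$.

*Proof.* By Claim 9, on a valid path violating this bound, the numbers $b_t\theta_t+1/50$ are nonnegative and sum to at most $3\tau/100$. On a fixed path, the $b_t\theta_t$ are independent and uniform on $[-1,1]$. The volume of the simplex and a union bound over all paths bound the probability by

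$$4^\tau\cdot2^{-\tau}\cdot\frac{(3\tau/100)^\tau}{\tau!}\le\Big(\frac{6\exp(1)}{100}\Big)^\tau<\frac16.\qquad∎$$

### The total score of the sample

Condition on the sample $x^1,\dots,x^n$ and on the mechanism's coins. This fixes the path taken. Let $n'$ be the number of nonzero sample points, and let $n_t\le n'$ be the number with $x^i_{v_t}\ne0$.

The likelihood of $\theta$ is proportional to $\prod_v\prod_i(1+\theta_vx^i_v)$. So the $\theta_v$ are independent under the posterior, and each $(1+\theta_v)/2$ has a Beta distribution. The posterior mean and variance of $\theta_t$ satisfy

$$\hat\theta_t=\frac{\sum_ix^i_{v_t}}{n_t+2},\qquad\operatorname{Var}\theta_t\le\frac1{n_t+3}.$$

Define

$$W=\sum_{t<\tau}b_t(n_t+2)(\hat\theta_t-\theta_t).$$

Under the posterior, its terms are independent with mean zero, so its conditional second moment is at most $\tau(n'+2)$. Put $\nu=\varepsilon n=\mathbb En'$. Removing the conditioning, Markov's inequality shows that each of

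$$n'\le6\nu,\qquad W^2\le6\tau(\nu+2)\tag{8}$$

holds with probability at least $5/6$.

A nonzero sample point $x^i$ is alive on an initial segment $v_0,\dots,v_{\tau_i-1}$ of the path, and its later path coordinates are zero. Therefore

$$s_{v_\tau}(x^i)-c_{\tau_i}=\sum_{t<\tau_i}b_t(x^i_{v_t}-\theta_t).$$

Summing over the nonzero points gives

$$\sum_{i:\,x^i\ne\mathbf0}\big(s_{v_\tau}(x^i)-c_{\tau_i}\big)=\sum_tb_t\big((n_t+2)\hat\theta_t-n_t\theta_t\big)=2\sum_tb_t\theta_t+W.\tag{9}$$

The score of a sample point never exceeds $3R+2\le4R$ in absolute value. On a valid path, Claim 9 therefore bounds the left side of (9) by $6Rn'$.

Suppose the mechanism is accurate with probability at least $2/3$. Since $1/3+3\cdot(1/6)<1$, there is an outcome on which the path is valid, the conclusion of Claim 10 holds, and both bounds in (8) hold. On that outcome, (9) gives

$$\frac\tau{50}\le72\,\nu\sqrt\tau+\sqrt{6\tau(\nu+2)}.$$

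For $\tau$ larger than an absolute constant, this forces $\nu=\Omega(\sqrt\tau)$. Since $\nu=200\alpha n$, we conclude that $n=\Omega(\sqrt k/\alpha)$. ∎

## 6. What remains open

At constant accuracy and confidence, and for large $d$ and $k$, the sample complexity of the Bayesian model is at least $\Omega(\min\{\sqrt k,\sqrt{\log d}\})$ and at most $\log^2k\cdot\Psi(d\log k)^{O(1)}$. We have not determined whether the dependence on $d$ is polylogarithmic. It would be if Lemma 5 held with $Kw$ polynomial in $\log\Delta$ and $1/\lambda$. We also do not know whether the factor $\log^2k$ can be reduced to $\log k$.
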